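\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Partial Cauchy data and critical potentials]
{Inverse boundary value problem with partial data for critical potentials in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Cauchy data on an arbitrary open part of the boundary of a planar domain determine every complex potential $q$ such that $|q|$ has relative form bound less than one. This includes all potentials in $L\log L$. Uniqueness fails, even for full data, at form bound one, in $L^1$, and in every Orlicz class not contained in $L\log L$.
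\end{abstract}

\maketitle

Fix a bounded domain $\Omega\subset\R^2$ with smooth boundary, not necessarily simply connected, and a nonempty open set $\widetilde\Gamma\subset\partial\Omega$. For a complex-valued $q\in L^1(\Omega)$ we study the equation
\begin{equation}\label{eq}
(\Delta+q)u=0\quad\mbox{in }\Omega .
\end{equation}
A solution is a function $u\in H^1(\Omega)$ with $qu\in L^1(\Omega)$ which satisfies \eqref{eq} in the sense of distributions. Its outer normal derivative is given by
$$
\Big\langle\frac{\partial u}{\partial\nu},\varphi\Big\rangle=\B_q(u,\varphi):=\int_\Omega(\nabla u\cdot\nabla\varphi-qu\varphi)\,dx,\qquad\varphi\in C^\infty(\overline\Omega).
$$
The Cauchy data on $\widetilde\Gamma$ are
\begin{equation}
\mathcal C_q(\widetilde\Gamma)=\left\{\Big(u,\frac{\partial u}{\partial\nu}\Big)\Big|_{\widetilde\Gamma};\ u\mbox{ solves \eqref{eq}},\ u|_{\partial\Omega\setminus\widetilde\Gamma}=0\right\}.
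\end{equation}

The question whether these data determine $q$ goes back to Calder\'on \cite{C}. For full data, $\widetilde\Gamma=\partial\Omega$, Bukhgeim \cite{Bu} found the method that treats general potentials in the plane. Uniqueness in $L^p(\Omega)$ was proved for $p>2$ by Imanuvilov and Yamamoto \cite{IY} (see also \cite{BIY}), and for $p>4/3$ by Bl{\aa}sten, Tzou and Wang \cite{BTW}. The range $p>1$ was reached recently, and independently, by C\^arstea and Wang \cite{CW} and by Feizmohammadi \cite{F}.

For the planar conductivity equation we mention Nachman \cite{N}, Astala and P\"aiv\"arinta \cite{AP}, and Nachman, Regev and Tataru \cite{NRT}. In dimensions $n\ge3$ the basic uniqueness theorem is due to Sylvester and Uhlmann \cite{SU}, and it holds for potentials in the critical space $L^{n/2}$, see \cite{DKS}.

For an arbitrary $\widetilde\Gamma$ much more regularity has been required. Imanuvilov, Uhlmann and Yamamoto \cite{IUY} proved uniqueness for potentials with several derivatives, and Guillarmou and Tzou \cite{GT} treated Riemann surfaces. The weakest assumption known to us is $q\in W^1_p(\Omega)$ with $p>2$, due to Imanuvilov and Yamamoto \cite{IY2}.

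We remove all differentiability from the partial data problem, go below every $L^p$ with $p>1$, and find where uniqueness ends. Let $a(q)\in[0,\infty]$ be the relative form bound of $|q|$, that is, the infimum of those $a\ge0$ for which there is a constant $C$ with
\begin{equation}\label{form}
\int_\Omega|q||u|^2dx\le a\int_\Omega|\nabla u|^2dx+C\int_\Omega|u|^2dx,\qquad\forall u\in H^1(\Omega).
\end{equation}
The condition $a(q)<1$ is the standard one for defining $-\Delta-q$ as a form perturbation of $-\Delta$. Our results are the following.

\begin{theorem}\label{main}
Let $q_1,q_2\in L^1(\Omega)$ satisfy $a(q_1)<1$ and $a(q_2)<1$. If $\mathcal C_{q_1}(\widetilde\Gamma)=\mathcal C_{q_2}(\widetilde\Gamma)$, then $q_1=q_2$.
\end{theorem}

Let us say that $q$ \emph{hides} a closed square $D\subset\Omega$ if $q=0$ on $D$ and $\mathcal C_{q+\widetilde q}(\partial\Omega)=\mathcal C_q(\partial\Omega)$ for every $\widetilde q\in L^\infty(\Omega)$ supported in $D$. Note that $a(q+\widetilde q)=a(q)$.

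\begin{theorem}\label{sharp}
{\bf A)} There is a compactly supported $q\ge0$ with $a(q)=1$ which hides a square and satisfies $\int_\Omega q\log^s(e+q)\,dx<\infty$ for all $s\in[0,1)$. Moreover, $\mathcal C_q(\partial\Omega)$ is the graph of a bounded operator from $H^{1/2}(\partial\Omega)$ to $H^{-1/2}(\partial\Omega)$.
\newline
{\bf B)} Let $\Psi:[0,\infty)\to[0,\infty)$ be nondecreasing with $\liminf_{t\to\infty}\Psi(t)/(t\log t)=0$. There is a compactly supported $q\in L^1(\Omega)$, $q\ge0$, with $a(q)=1$ which hides a square and satisfies $\int_\Omega\Psi(q)\,dx<\infty$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Psi:[0,\infty)\to[0,\infty)$ be nondecreasing. The map $q\mapsto\mathcal C_q(\widetilde\Gamma)$ is injective on $\{q\in L^1(\Omega);\ \int_\Omega\Psi(|q|)\,dx<\infty\}$ if and only if
$$
\liminf_{t\to\infty}\frac{\Psi(t)}{t\log t}>0 .
$$
In particular it is injective on $L\log L(\Omega)$, hence on $L^p(\Omega)$ for all $p>1$, and it is not injective on $L^1(\Omega)$.
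\end{corollary}

No assumption on Dirichlet eigenvalues is made. All our conditions concern $|q|$, and we do not decide whether less may be required of the negative part of a real potential.

The proof of Theorem \ref{main} uses Neumann series of Bukhgeim's type \cite{Bu,IY}. Holomorphic phases which are real on the inaccessible boundary come from \cite{IUY,GT}, and odd reflection was used for partial data by Isakov \cite{Is}. As in \cite{CW}, we discard a tail of the series and estimate the other terms through the moduli of their kernels. The new step replaces the stationary phase argument. Our phase depends linearly on a parameter $\theta\in\R^3$, and the integral identity becomes a statement about the Fourier transform of a measure on $\R^3$. The leading term of this measure is carried by a surface, while all corrections are absolutely continuous. Therefore the leading term vanishes by itself.

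Theorem \ref{sharp} has two predecessors. Greenleaf, Lassas and Uhlmann \cite{GLU} shielded a region by a non-integrable barrier, and Kenig and Nadirashvili \cite{KN} showed that unique continuation fails for $L^1$ potentials. We build an integrable shield from narrow resonant wells, of the kind that approximates planar point interactions \cite{AGHH}.

\vspace{0.3cm}

{\bf Notations.} The letters $C,c$ denote positive constants which may change from line to line, $B(x,r)$ is the ball with center $x$ and radius $r$, and $1_M$ is the indicator of a set $M$. We fix a smooth $\eta:[0,\infty)\to[0,1]$ with $\eta=1$ on $[0,\frac12]$ and $\eta=0$ on $[1,\infty)$. For a finite complex measure $\mu$ on $\R^3$ we put $\widehat\mu(\theta)=\int e^{i\theta\cdot Y}d\mu(Y)$. The image of a measure $\mu$ under a map $X$ is $X_*\mu$.

\vspace{0.3cm}

We need three classical facts.

\begin{proposition}\label{surface}
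Let $R$ be a connected noncompact Riemann surface.
\newline
{\bf A)} Arbitrary values on a finite subset of $R$ are attained by a holomorphic function on $R$.
\newline
{\bf B)} There is a holomorphic $z:R\to\C$ such that $dz$ has no zeros.
\newline
{\bf C)} There is a function $E$, holomorphic on $R\times R$ off the diagonal, such that $E(x,w)-\frac1{\pi(z(x)-z(w))}$ extends holomorphically to a neighborhood of the diagonal.
\end{proposition}

For A) see \cite[Theorem 26.7]{Fo}. Part B) is the theorem of Gunning and Narasimhan \cite{GN}. Part C) is a first Cousin problem on the Stein manifold $R\times R$ (\cite[Corollary 26.8]{Fo}), for the cover by the complement of the diagonal and a small neighborhood of the diagonal. It is solvable by \cite[Theorem 5.5.1]{Ho}.

The function $z$ is a local coordinate everywhere. On $R$, the distance $d$, the area $dA$, the gradient and $\Delta=4\partial_z\partial_{\overline z}$ refer to the flat metric $|dz|^2$. For compactly supported $g\in L^1(R)$ we define
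$$
\partial_{\overline z}^{-1}g(x)=\int_RE(x,w)g(w)\,dA(w),\qquad
\partial_z^{-1}g(x)=\int_R\overline{E(x,w)}g(w)\,dA(w).
$$
By C), these are right inverses of $\partial_{\overline z}$ and $\partial_z$ in the sense of distributions. By elliptic regularity they map compactly supported $L^2$ functions into $H^1_{loc}(R)$.

\vspace{0.3cm}

{\bf Proof of Theorem \ref{main}.} Put $q=q_1-q_2$ and fix a small closed arc $\gamma\subset\widetilde\Gamma$. Let $u_1$ and $v$ solve \eqref{eq} with the potentials $q_1$ and $q_2$ respectively, and let both have traces supported in $\gamma$. Then
\begin{equation}\label{orth}
\int_\Omega qu_1v\,dx=0 .
\end{equation}
Indeed, by \eqref{form} the forms $\B_{q_j}$ are bounded on $H^1(\Omega)$. There is a solution $u_2$ for $q_2$ with $u_1-u_2\in H^1_0(\Omega)$ and with the same normal derivative as $u_1$ on $\widetilde\Gamma$. The trace of $v$ is an $H^{1/2}$ limit of functions in $C_0^\infty(\widetilde\Gamma)$, so $\B_{q_1}(u_1,v)=\B_{q_2}(u_2,v)$. Since $v$ is a solution, $\B_{q_2}(u_2,v)=\B_{q_2}(u_1,v)$, and \eqref{orth} follows.

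We now double the domain. Pushing the interior of $\gamma$ slightly outward, we obtain a bounded smooth domain $\Omega'\supset\Omega$ with $\partial\Omega\setminus\gamma\subset\partial\Omega'$, and a point $x_*\in\partial\Omega'\setminus\overline\Omega$. The Schottky double of $\Omega'$ consists of two copies of $\overline{\Omega'}$ glued along the boundary. It is a compact connected Riemann surface in which $\overline{\Omega'}$ is smoothly embedded. It carries an anticonformal involution $\sigma$ which exchanges the copies and whose fixed set is $\partial\Omega'$. Let $R$ be the double with $x_*$ removed, and let $z$ and $E$ be as in Proposition \ref{surface}. Then $\sigma$ acts on $R$, and $K=\overline\Omega\cup\sigma(\overline\Omega)$ is a compact subset of $R$.

Define $Q_j\in L^1(R)$ by requiring that the measure $Q_jdA$ equal $q_jdx$ on $\Omega$, be invariant under $\sigma$, and vanish outside $K$. Put $Q=Q_1-Q_2$. The Dirichlet integral is invariant under conformal and anticonformal maps. Hence \eqref{form}, applied to $u$ and to $u\circ\sigma$, gives a number $a<1$ such that
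\begin{equation}\label{formR}
\int_R|Q_j||u|^2dA\le a\int_K|\nabla u|^2dA+C\int_K|u|^2dA,\qquad u\in H^1_{loc}(R),\ j=1,2 .
\end{equation}
For the same reason, if $U\in H^1_{loc}(R)$ satisfies $(\Delta+Q_j)U=0$ near $K$, then $(U-U\circ\sigma)|_\Omega$ solves \eqref{eq} with the potential $q_j$. Its trace is supported in $\gamma$, because $\sigma$ fixes $\partial\Omega\setminus\gamma$.

Let $\mathcal A$ be the real vector space of holomorphic functions $\Phi$ on $R$ with $\Phi\circ\sigma=\overline\Phi$. It contains $F+\overline{F\circ\sigma}$ for every holomorphic $F$, so by Proposition \ref{surface} A) it has nonconstant elements. Fix any nonconstant $\Phi\in\mathcal A$, and for $\theta\in\R^3$ set
$$
\Phi_\theta=\theta_1\Phi+\theta_2\Phi^2+\theta_3\Phi^3\in\mathcal A,\qquad X=2\im(\Phi,\Phi^2,\Phi^3):R\to\R^3 .
$$
Then $\Phi_\theta-\overline{\Phi_\theta}=i\theta\cdot X$, and $\Phi_\theta$ is nonconstant for $\theta\ne0$.

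Take $\chi\in C_0^\infty(R)$ with $0\le\chi\le1$ and $\chi=1$ near $K$, and let $K_1=\supp\chi$. We look for solutions of the form
\begin{equation}\label{cgo}
U=e^{\Phi_\theta}m_1,\qquad V=e^{-\overline{\Phi_\theta}}m_2,\qquad m_j=\sum_{n=0}^\infty G_j^n1,
\end{equation}
where
\begin{align*}
G_1m&=-\tfrac14\partial_{\overline z}^{-1}\big(\chi e^{-i\theta\cdot X}\partial_z^{-1}(e^{i\theta\cdot X}Q_1m)\big),\\
G_2m&=-\tfrac14\partial_z^{-1}\big(\chi e^{-i\theta\cdot X}\partial_{\overline z}^{-1}(e^{i\theta\cdot X}Q_2m)\big).
\end{align*}
The series will converge in $\mathcal H=L^2(K,(|Q_1|+|Q_2|)dA)$, which we equip with the equivalent norm
$$
\|m\|=\max_{j=1,2}\|m\|_{L^2(|Q_j|dA)} .
$$
Operator norms below refer to this norm. Note that $1\in\mathcal H$ and
\begin{equation}\label{pair}
\|m\circ\sigma\|=\|m\|,\qquad\int_R|Q||m||m'|\,dA\le2\|m\|\|m'\| .
\end{equation}

Choose $\epsilon_0\in(0,1)$ so that $z$ maps $B(x,\epsilon_0)$ isometrically onto a disc for every $x$ in a neighborhood of $K_1$. For $\epsilon<\epsilon_0$ put
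$$
k(x,w)=\frac{1_{\{d(x,w)<\epsilon\}}}{2\pi d(x,w)},\qquad Tf(x)=\int_{K_1}k(x,w)f(w)\,dA(w).
$$
The assumption $a<1$ enters through the next estimate.

\begin{proposition}\label{near}
There exist $\epsilon\in(0,\epsilon_0)$ and $b<1$ such that
$$
\int_R|Q_j||Tf|^2dA\le b\int_{K_1}|f|^2dA,\qquad f\in L^2(K_1),\ j=1,2 .
$$
\end{proposition}

{\bf Proof.} Fix $a'\in(a,1)$. Cover $K$ by finitely many balls $O_l$ of radius $\epsilon_0$ centered in $K$, and identify each of them with a planar disc by means of $z$. Take nonnegative $\varphi_l\in C_0^\infty(O_l)$ with $\sum\varphi_l^2\le1$, with equality on $K$. Take $\psi_l\in C_0^\infty(O_l)$ with $0\le\psi_l\le1$ and $\psi_l=1$ on $\supp\varphi_l$. Applying \eqref{formR} to $\psi_lg$, we find $\lambda>0$ such that
$$
\int_{\supp\varphi_l}|Q_j||g|^2dA\le a'\int_{\R^2}(|\nabla g|^2+\lambda^2|g|^2)\,dx,\qquad g\in H^1(\R^2).
$$
Let $J=(\lambda^2-\Delta)^{-1/2}$ on $\R^2$. For $g=Jh$ the right-hand side equals $a'\|h\|^2_{L^2}$. The operator $J$ is convolution with $e^{-\lambda|x|}/(2\pi|x|)$.

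We may assume $f\ge0$, and we extend $f$ by zero. Let $\epsilon$ be smaller than the distance from $\supp\varphi_l$ to $\partial O_l$ for all $l$. Since $\varphi_l(x)\le\varphi_l(w)+C\epsilon$ when $d(x,w)<\epsilon$, we have
$$
\varphi_lTf\le e^{\lambda\epsilon}J\big((\varphi_l+C\epsilon)1_{O_l}f\big)\quad\mbox{on }\supp\varphi_l .
$$
Squaring, integrating and summing over $l$, we obtain
$$
\int_R|Q_j||Tf|^2dA\le a'e^{2\lambda\epsilon}\int_{K_1}\sum_l(\varphi_l+C\epsilon)^2f^2dA\le a'e^{2\lambda\epsilon}(1+C\epsilon)\int_{K_1}f^2dA .
$$
Here $\lambda$ and $C$ do not depend on $\epsilon$, so a small $\epsilon$ gives the claim. $\blacksquare$

From now on this $\epsilon$ is fixed. Near $K_1\times K_1$ write
$$
E=E_0+E_1,\qquad E_0(x,w)=\frac{\eta(d(x,w)/\epsilon)}{\pi(z(x)-z(w))},
$$
with $E_0=0$ for $d(x,w)\ge\epsilon$. Then $|E_0|\le2k$ and $E_1$ is smooth. Set
\begin{align*}
\alpha_1(x,w,y)&=-\tfrac14\chi(w)E_0(x,w)\overline{E_0(w,y)},\\
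\beta_1(x,w,y)&=-\tfrac14\chi(w)\big(E_1(x,w)\overline{E(w,y)}+E_0(x,w)\overline{E_1(w,y)}\big),
\end{align*}
and $\alpha_2=\overline{\alpha_1}$, $\beta_2=\overline{\beta_1}$. Then $G_j=A_j+S_j$, where
\begin{equation}\label{Aj}
A_jm(x)=\iint\alpha_j(x,w,y)e^{i\theta\cdot(X(y)-X(w))}Q_j(y)m(y)\,dA(w)dA(y),
\end{equation}
and $S_j$ is given by the same formula with $\beta_j$ in place of $\alpha_j$.

Let $A_j^+$ and $S_j^+$ be the operators obtained by deleting the exponential and replacing $\alpha_j,\beta_j,Q_j$ by their moduli. They do not depend on $\theta$. Denote by $T_j^*$ the adjoint of $T:L^2(K_1)\to L^2(|Q_j|dA)$. Since $k$ is symmetric, $A_j^+|m|\le TT_j^*|m|$. Furthermore, for $x,y\in K$ and $w\in K_1$,
\begin{equation}\label{beta}
|\beta_j|\le\frac C{d(x,w)}+\frac C{d(y,w)},\qquad|\nabla_w\beta_j|\le\frac C{d(x,w)^2}+\frac C{d(y,w)^2},
\end{equation}
so that $\int|\beta_j|\,dA(w)\le C$. Proposition \ref{near} and the integrability of $Q_1,Q_2$ therefore give
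\begin{equation}\label{plus}
\|A_j\|\le\|A_j^+\|\le b<1,\qquad\|S_j\|\le\|S_j^+\|\le C .
\end{equation}
The operator $S_j$ also decays, in all directions of $\theta$.

\begin{proposition}\label{far}
There exists $\delta>0$ such that $\|S_j\|\le C|\theta|^{-\delta}$ for $|\theta|\ge1$.
\end{proposition}

{\bf Proof.} It suffices to show that
\begin{equation}\label{osc}
\sup_{x,y\in K}\left|\int_R\beta_j(x,w,y)e^{-i\theta\cdot X(w)}dA(w)\right|\le C|\theta|^{-\delta}.
\end{equation}
Write $\theta=\tau\omega$ with $\tau=|\theta|$, and let $h_\omega=\partial_z\Phi_\omega$. There is $\kappa\in(0,1]$ such that
\begin{equation}\label{sub}
\mbox{area}\,\{w\in K_1;\ |h_\omega(w)|\le t\}\le Ct^\kappa,\qquad0<t\le1,\ |\omega|=1 .
\end{equation}
To see this, fix $w_0\in K_1$ and a unit vector $\omega_0$. The function $h_\omega(w)$ is holomorphic in $(w,\omega)\in R\times\C^3$, and $h_{\omega_0}\not\equiv0$ near $w_0$. By the Weierstrass preparation theorem, near $(w_0,\omega_0)$ we have $|h_\omega(w)|\ge c|p_\omega(z(w))|$, where $p_\omega$ is a monic polynomial of a fixed degree $n\ge0$. If $n\ge1$, the set $\{|p_\omega|\le t\}$ is covered by $n$ discs of radius $t^{1/n}$. Compactness now gives \eqref{sub}.

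For $0<t\le\epsilon_0$ put
$$
\zeta(w)=\Big(1-\eta\Big(\frac{|h_\omega(w)|}t\Big)\Big)\Big(1-\eta\Big(\frac{d(x,w)}t\Big)\Big)\Big(1-\eta\Big(\frac{d(y,w)}t\Big)\Big).
$$
By \eqref{beta}, $\beta_j(x,\cdot,y)$ is bounded in $L^{3/2}(K_1)$. By \eqref{sub} and H\"older's inequality, $(1-\zeta)\beta_j$ contributes at most $Ct^{\kappa/3}$ to \eqref{osc}.

On $K_1\cap\supp\zeta$ the functions $\beta_j$, $1/h_\omega$ and $\nabla\zeta$ are $O(t^{-1})$, and the gradients of the first two are $O(t^{-2})$. Since $\partial_ze^{-i\theta\cdot X}=-\tau h_\omega e^{-i\theta\cdot X}$, integration by parts gives
$$
\left|\int_R\zeta\beta_je^{-i\theta\cdot X}dA\right|\le\frac1\tau\int_R\Big|\partial_z\Big(\frac{\zeta\beta_j}{h_\omega}\Big)\Big|dA\le\frac C{\tau t^3}.
$$
The choice $t=\epsilon_0\tau^{-1/4}$ proves \eqref{osc} with $\delta=\kappa/12$. $\blacksquare$

Hence there is $\tau_0\ge1$ such that $\|S_j\|\le(1-b)/2$ for $|\theta|\ge\tau_0$. For such $\theta$ the series in \eqref{cgo} converge in $\mathcal H$, and $m_j=1+G_jm_j$.

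The right-hand side of this equation is defined on all of $R$, and we use it to extend $m_j$. On $K_1$ the inner Cauchy transform in $G_jm_j$ is bounded in modulus by $2T_j^*|m_j|+C\|Q_jm_j\|_{L^1}$, which belongs to $L^2(K_1)$. Thus $m_j\in H^1_{loc}(R)$. Near $K$ we have
$$
4\partial_{\overline z}U=-e^{\overline{\Phi_\theta}}\partial_z^{-1}(e^{-\overline{\Phi_\theta}}Q_1U),\qquad
4\partial_zV=-e^{-\Phi_\theta}\partial_{\overline z}^{-1}(e^{\Phi_\theta}Q_2V).
$$
Applying $\partial_z$ and $\partial_{\overline z}$ respectively, we get $(\Delta+Q_1)U=0$ and $(\Delta+Q_2)V=0$ near $K$.

We insert $u_1=U-U\circ\sigma$ and $v=V-V\circ\sigma$ into \eqref{orth}. By the invariance of $Q\,dA$, the integral equals $\int_RQU(V-V\circ\sigma)\,dA$. Since $V\circ\sigma=e^{-\Phi_\theta}(m_2\circ\sigma)$, we obtain
\begin{equation}\label{identity}
\int_RQ\,m_1\big(e^{i\theta\cdot X}m_2-m_2\circ\sigma\big)dA=0,\qquad|\theta|\ge\tau_0 .
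\end{equation}

Next we truncate the series. Expanding the powers of $A_j+S_j$, we write $m_j=\sum_WW_j1$. Here $W$ runs over all finite words in two letters $A,S$, including the empty word, and $W_j$ is the corresponding product of $A_j$ and $S_j$. Let $W_j^+$ be the same product of $A_j^+$ and $S_j^+$. The words with exactly $l$ letters $S$ are $A^{n_0}SA^{n_1}\cdots SA^{n_l}$ with $n_0,\dots,n_l\ge0$. By \eqref{plus}, summation over these words gives
\begin{equation}\label{words}
\sum\|W_j\|\le\frac{\|S_j\|^l}{(1-b)^{l+1}},\qquad\sum\|W_j^+\|\le\frac{C^l}{(1-b)^{l+1}} .
\end{equation}
Fix an integer $N\ge2/\delta$. Let $\mathcal W$ be the set of words with fewer than $N$ letters $S$, and put $m_j^\sharp=\sum_{W\in\mathcal W}W_j1$. By \eqref{words},
\begin{equation}\label{abs}
\sum_{W\in\mathcal W}\|W_j^+1\|<\infty,
\end{equation}
so $m_j^\sharp$ is defined for all $\theta\in\R^3$ and is bounded in $\mathcal H$. By \eqref{words} and Proposition \ref{far}, $\|m_j-m_j^\sharp\|\le C|\theta|^{-2}$ for $|\theta|\ge\tau_0$. Set
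$$
I(\theta)=\int_RQ\,m_1^\sharp\big(e^{i\theta\cdot X}m_2^\sharp-m_2^\sharp\circ\sigma\big)dA .
$$
From \eqref{pair} and \eqref{identity} we get $|I(\theta)|\le C(1+|\theta|)^{-2}$, and therefore
\begin{equation}\label{L2}
I\in L^2(\R^3).
\end{equation}

To identify $I$ as a Fourier transform we use the following fact.

\begin{proposition}\label{ac}
Let $n\ge1$, $s\in\{0,1\}$ and $F\in L^1(R^{2n+1})$. The image of the measure with density $F$ under the map
\begin{equation}\label{Y}
(x,w_1,y_1,\dots,w_n,y_n)\mapsto sX(x)+\sum_{l=1}^n\big(X(y_l)-X(w_l)\big)
\end{equation}
is absolutely continuous on $\R^3$, with total variation at most $\|F\|_{L^1}$.
\end{proposition}

{\bf Proof.} The bound on the variation is clear. By Fubini's theorem it remains to show that null sets have null preimages under $H(w,y)=X(y)-X(w)$.

In terms of $\Phi=\xi_1+i\xi_2$, the first two components of $X$ are $2\xi_2$ and $4\xi_1\xi_2$. Hence $dX$ has rank two at a point $y$ where $d\Phi\ne0$ and $\im\Phi\ne0$. Let $\omega\ne0$ be normal to the range of $dX(y)$. The function $\omega\cdot X=2\im\Phi_\omega$ is not constant, so $\omega\cdot dX(w)\ne0$ for some $w$. At $(w,y)$ the map $H$ has rank three. As $H$ is real analytic and $R\times R$ is connected, $H$ is a submersion outside a closed null set. Under a submersion null sets have null preimages. $\blacksquare$

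We expand $I(\theta)$ as a sum over pairs $(W,W')\in\mathcal W\times\mathcal W$. The pair of empty words contributes
$$
\int_RQ(e^{i\theta\cdot X}-1)\,dA=\widehat{\mu_0}(\theta),\qquad\mu_0=X_*(Q\,dA)-\Big(\int_RQ\,dA\Big)\delta_0,
$$
where $\delta_0$ is the unit mass at the origin.

Consider any other pair, of total length $n\ge1$. It contributes two integrals, one with the factor $e^{i\theta\cdot X(x)}$ and one without it. Write out all operators by \eqref{Aj}. Each letter brings two variables $w_l,y_l$, and it depends on $\theta$ only through $e^{i\theta\cdot(X(y_l)-X(w_l))}$. So each of the two integrals has the form $\int Fe^{i\theta\cdot Y}$, where $Y$ is the map \eqref{Y} and $F$ is independent of $\theta$. By \eqref{pair},
$$
\|F\|_{L^1(R^{2n+1})}\le2\,\|W_1^+1\|\,\|(W')_2^+1\| .
$$
These bounds are summable by \eqref{abs}. Proposition \ref{ac} thus yields $I=\widehat{\mu_0}+\widehat{\mu_1}$, where $\mu_1$ is a finite absolutely continuous measure.

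By \eqref{L2} and Plancherel's theorem, $\mu_0+\mu_1$ is absolutely continuous, and hence so is $\mu_0$. But $\mu_0$ is carried by $X(K)\cup\{0\}$, which is a null set in $\R^3$. Therefore $\mu_0=0$. The set $X^{-1}(0)\subset\{\im\Phi=0\}$ has zero area, so $\mu_0(\{0\})=0$ means that $\int_RQ\,dA=0$. Taking $\theta=(\frac12,0,0)$ in $\widehat{\mu_0}(\theta)=0$, we arrive at
\begin{equation}\label{SW}
\int_RQe^{i\im\Phi}dA=0,\qquad\forall\Phi\in\mathcal A .
\end{equation}
Constant elements of $\mathcal A$ are real, so for them \eqref{SW} is the equality $\int_RQ\,dA=0$.

Let $K'$ be the compact Hausdorff space obtained from $K$ by collapsing $K\cap\partial\Omega'$ to a point. The functions $e^{i\im\Phi}$, $\Phi\in\mathcal A$, equal $1$ on $K\cap\partial\Omega'$. Their span is a subalgebra of $C(K')$ which contains the constants and is closed under conjugation.

This algebra separates points. Indeed, let $x\ne y$ be points of $K$ with $\sigma(x)\ne x$. Choose a holomorphic $F$ with $F(x)=i$ and $F=0$ on $\{\sigma(x),y,\sigma(y)\}\setminus\{x\}$. Then $\Phi=F+\overline{F\circ\sigma}$ satisfies $\im\Phi(x)=1$ and $\im\Phi(y)\in\{0,-1\}$.

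By the Stone--Weierstrass theorem the algebra is dense in $C(K')$. So \eqref{SW} gives $\int_\Omega q\varphi\,dx=0$ for all $\varphi\in C_0^\infty(\Omega)$, that is, $q_1=q_2$. $\square$

\vspace{0.3cm}

{\bf Proof of Theorem \ref{sharp}.} After a translation and a dilation we may assume that $[-2,2]^2\subset\Omega$. This preserves $a(q)$, and it replaces $\Psi(t)$ by $\Psi(ct)$, which satisfies the same hypothesis. Let $D=[-1,1]^2$, $|x|_\infty=\max(|x_1|,|x_2|)$ and
$$
F_n=\{1+2^{-n-1}\le|x|_\infty\le1+2^{-n}\},\qquad n\ge1 .
$$
We divide $F_n$ into $2^{n-1}$ rings $Z=\{t\le|x|_\infty\le t+4^{-n}\}$, and each ring into squares $P$ of side $4^{-n}$. Thus $F_n$ contains at most $C8^n$ squares. Numbers $L_n\ge16^n$ will be chosen at the end.

For a square $P\subset F_n$ with center $x_P$ put
$$
r=|x-x_P|,\qquad\rho_n=4^{-n-1},\qquad r_n=\rho_ne^{-L_n},\qquad B_P=B(x_P,\rho_n).
$$
Let $M_Pu(r)$, $r\le2\rho_n$, be the mean of $u$ over the circle of radius $r$ about $x_P$. We regard it as a radial function. The operator $M_P$ is an orthogonal projection for the Dirichlet integral and for $L^2$ with any radial weight, on discs centered at $x_P$. Define
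$$
\phi_P=\begin{cases}L_n+\frac12(1-r^2/r_n^2),&r\le r_n,\\ \log(\rho_n/r),&r_n\le r\le\rho_n,\\ 0,&r\ge\rho_n,\end{cases}
\qquad
q_P=\begin{cases}\dfrac2{r_n^2\phi_P},&r\le r_n,\\ 0,&r>r_n.\end{cases}
$$
Let $q=\sum_Pq_P$ and $\B=\B_q$. The function $\phi_P$ is positive and $C^1$ in $B_P$, and it solves $(\Delta+q)\phi_P=0$ there. Green's formula gives
\begin{equation}\label{layer}
\B(\phi_P,\varphi)=-2\pi M_P\varphi(\rho_n),\qquad\varphi\in H^1(\Omega).
\end{equation}
By direct computation,
\begin{equation}\label{well}
\begin{gathered}
q_P\le t_n:=\frac2{L_nr_n^2},\qquad\int q_P\,dx\le\frac{2\pi}{L_n},\qquad\int q\phi_P\,dx=2\pi,\\
\int|\nabla\phi_P|^2dx=\int q\phi_P^2\,dx=2\pi\Big(L_n+\frac14\Big),\qquad\|\phi_P\|_{L^2}\le C\rho_n .
\end{gathered}
\end{equation}
In particular $q\in L^1(\Omega)$, and $q$ is bounded outside every neighborhood of $D$.

Call $v$ \emph{balanced} in $P$ if $M_Pv(r)=0$ for $0<r\le\rho_n$. For such $v\in H^1(P)$,
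\begin{equation}\label{bal}
\int_{B_P}q|v|^2dx\le\frac12\int_{B_P}|\nabla v|^2dx,\qquad\int_P|v|^2dx\le C16^{-n}\int_P|\nabla v|^2dx .
\end{equation}
The first estimate follows from $r^2q_P\le2/L_n\le\frac12$ and Wirtinger's inequality on circles, and it needs only $v\in H^1(B_P)$. The second is Poincar\'e's inequality, since $v$ has mean zero on $B_P$.

Let us check that $a(q)=1$. Testing \eqref{form} with $\phi_P$ and letting $n\to\infty$, we see from \eqref{well} that $a(q)\ge1$. For the converse, note that $\B(g,\overline g)=\int\phi_P^2|\nabla(g/\phi_P)|^2dx\ge0$ for $g\in C_0^\infty(B_P)$. By density $\B(g,\overline g)\ge0$ on $H^1_0(B_P)$. Given $u\in H^1(\Omega)$, put $u_P=M_Pu(\rho_n)$. On $B_P$ the function $u-u_P$ is the orthogonal sum of $M_Pu-u_P\in H_0^1(B_P)$ and the balanced function $u-M_Pu$. Hence
$$
\int_Pq|u-u_P|^2dx\le\int_P|\nabla u|^2dx .
$$
The trace inequality gives $|u_P|^2\le C\int_P(|\nabla u|^2+16^n|u|^2)dx$. Since $\int q_P\,dx\le2\pi16^{-n}$, for every $\epsilon>0$ we get
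$$
\int_Pq|u|^2dx\le(1+\epsilon+C_\epsilon16^{-n})\int_P|\nabla u|^2dx+C_\epsilon\int_P|u|^2dx .
$$
We sum this over the squares with $C_\epsilon16^{-n}\le\epsilon$. On the finitely many remaining squares $q$ is bounded. Thus $a(q)\le1+2\epsilon$, and so $a(q)=1$.

We now describe the solutions outside $D$. Let $\mathcal V$ be the closed subspace of functions in $H^1(\Omega)$ which vanish on $D$ and are balanced in every $P$, and let $\mathcal V_0=\mathcal V\cap H_0^1(\Omega)$. By \eqref{bal}, the form $\B$ is bounded on $\mathcal V$ and coercive on $\mathcal V_0$. Every $f\in H^{1/2}(\partial\Omega)$ has an extension supported near $\partial\Omega$, and this extension lies in $\mathcal V$. By the Lax--Milgram theorem there is a unique $v_f\in\mathcal V$ with
\begin{equation}\label{vf}
v_f|_{\partial\Omega}=f,\qquad\B(v_f,\varphi)=0\quad\forall\varphi\in\mathcal V_0 .
\end{equation}
It is harmonic near $\partial\Omega$, and $\Lambda f=\partial v_f/\partial\nu$ defines a bounded operator from $H^{1/2}(\partial\Omega)$ to $H^{-1/2}(\partial\Omega)$.

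For a ring $Z=\{t\le|x|_\infty\le t+4^{-n}\}$, let $\zeta_Z$ be the continuous function of $|x|_\infty$ which equals $1$ up to $t$, equals $0$ from $t+\rho_n$ on, and is affine in between. On each disc $B_P$ it is identically $1$ or identically $0$, so multiplication by $\zeta_Z$ preserves balance. If $v\in H^1(\Omega)$ is balanced in every $P$, then \eqref{bal} gives $\|v\nabla\zeta_Z\|_{L^2}\le C\|\nabla v\|_{L^2(Z)}$. Consequently
\begin{equation}\label{cut}
(1-\zeta_Z)v\to1_{\Omega\setminus D}v\quad\mbox{in }H^1(\Omega)\quad\mbox{as }n\to\infty .
\end{equation}

The function $v_f$ decays very fast towards $D$, by the hole-filling argument. Let $\mathcal E(t)=\int_{|x|_\infty<t}|\nabla v_f|^2dx$. Taking $\varphi=\zeta_Z\overline{v_f}$ in \eqref{vf} and using \eqref{bal}, we obtain
\begin{align*}
\tfrac12\mathcal E(t)&\le\int\zeta_Z(|\nabla v_f|^2-q|v_f|^2)\,dx\\
&=-\int\overline{v_f}\,\nabla v_f\cdot\nabla\zeta_Z\,dx\le C\big(\mathcal E(t+4^{-n})-\mathcal E(t)\big).
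\end{align*}
Thus $\mathcal E(t)\le\vartheta\,\mathcal E(t+4^{-n})$ with an absolute constant $\vartheta<1$. There are $2^{n-1}-1$ rings in $F_1\cup\dots\cup F_{n-1}$, so
\begin{equation}\label{decay}
\int_{F_n}|\nabla v_f|^2dx\le Ce^{-c2^n}\|f\|^2_{H^{1/2}(\partial\Omega)} .
\end{equation}

Radial test functions supported in the annulus $\rho_n<r<2\rho_n$ belong to $\mathcal V_0$. Hence $M_Pv_f$ is harmonic in this annulus. It vanishes at $r=\rho_n$, so it equals $c_P(f)\log(\rho_n/r)$ there, with
\begin{equation}\label{cP}
|c_P(f)|^2\le C\int_P|\nabla v_f|^2dx .
\end{equation}

\begin{proposition}\label{data}
For every $\widetilde q\in L^\infty(\Omega)$ supported in $D$, the set $\mathcal C_{q+\widetilde q}(\partial\Omega)$ consists exactly of the pairs $(f,\Lambda f)$, $f\in H^{1/2}(\partial\Omega)$, such that
\begin{equation}\label{cond}
\sum_{n=1}^\infty L_n\sum_{P\subset F_n}|c_P(f)|^2<\infty .
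\end{equation}
\end{proposition}

{\bf Proof.} Put $u_f=v_f+\sum_Pc_P(f)\phi_P$. The sum is locally finite in $\Omega\setminus D$. Let $\varphi$ be Lipschitz with compact support in $\Omega\setminus D$, and let $\varphi_P=\eta(r/(2\rho_n))M_P\varphi$. Only finitely many $\varphi_P$ are nonzero, and $\varphi-\sum\varphi_P\in\mathcal V_0$. Since $\varphi_P$ is radial and $v_f$ is balanced,
$$
\B(v_f,\varphi_P)=-2\pi c_P(f)\int_{\rho_n}^{2\rho_n}\varphi_P'(r)\,dr=2\pi c_P(f)M_P\varphi(\rho_n).
$$
Together with \eqref{vf} and \eqref{layer} this gives $\B(u_f,\varphi)=0$. So $(\Delta+q)u_f=0$ in $\Omega\setminus D$ for every $f$.

Assume \eqref{cond}. By \eqref{well}, $u_f\in H^1(\Omega)$, and $u_f=0$ on $D$. Also $qu_f\in L^1(\Omega)$, because $\int q|v_f|\,dx<\infty$ by \eqref{bal}, and $\sum|c_P(f)|<\infty$ by \eqref{decay} and \eqref{cP}. Let $\varphi\in C_0^\infty(\Omega)$ and $Z\subset F_n$. Since $u_f=v_f$ where $\nabla\zeta_Z\ne0$,
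\begin{align*}
|\B(u_f,\varphi)|&=|\B(u_f,\zeta_Z\varphi)|\\
&\le C4^n\int_{F_n}|\nabla v_f|\,dx+C\int_{1<|x|_\infty<1+2^{-n}}(|\nabla u_f|+q|u_f|)\,dx .
\end{align*}
By \eqref{decay} the right-hand side tends to zero as $n\to\infty$. As $\widetilde qu_f=0$, the function $u_f$ solves \eqref{eq} in $\Omega$ with the potential $q+\widetilde q$. Its Cauchy data are $(f,\Lambda f)$.

Conversely, let $u$ solve \eqref{eq} with the potential $q+\widetilde q$, and let $f$ be its trace. In $B_P$ the function $g=M_Pu$ is a radial $H^1$ solution for the bounded potential $q_P$. It is therefore $C^1$ and satisfies the Volterra equation
$$
g(r)=g(0)-\int_0^rt\log(r/t)q_P(t)g(t)\,dt,
$$
so it is determined by $g(0)$. Hence $M_Pu=c_P'\phi_P$ in $B_P$ for some $c_P'$. Since $\|M_Pu\|_{H^1(B_P)}\le\|u\|_{H^1(B_P)}$, the series $\sum c_P'\phi_P$ converges in $H^1(\Omega)$. Thus the numbers $c_P'$ satisfy \eqref{cond}, and $u-\sum c_P'\phi_P$ is balanced in every $P$. By \eqref{cut},
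$$
v=1_{\Omega\setminus D}\Big(u-\sum_Pc_P'\phi_P\Big)\in\mathcal V .
$$
If $\varphi\in\mathcal V_0$ vanishes near $D$, then $\B(v,\varphi)=0$ by the equation for $u$ and \eqref{layer}. Such $\varphi$ are dense in $\mathcal V_0$ by \eqref{cut}, so $v=v_f$. In particular $\partial u/\partial\nu=\Lambda f$. Finally, $u-u_f=\sum(c_P'-c_P(f))\phi_P$ solves the equation in $\Omega\setminus D$. By \eqref{layer} this forces $c_P'=c_P(f)$, and \eqref{cond} holds. $\blacksquare$

The description in Proposition \ref{data} does not involve $\widetilde q$. Hence $q$ hides $D$ for every choice of $L_n\ge16^n$. It remains to choose these numbers. Note that $t_n=2e^{2L_n}/(L_n\rho_n^2)$ satisfies $\log(e+t_n)\le CL_n$.

For A) take $L_n=16^{n^2}$. By \eqref{decay} and \eqref{cP}, condition \eqref{cond} holds for every $f$, so $\mathcal C_q(\partial\Omega)$ is the graph of $\Lambda$. By \eqref{well},
$$
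\int_\Omega q\log^s(e+q)\,dx\le C\sum_{n=1}^\infty8^nL_n^{s-1}<\infty,\qquad0\le s<1 .
$$

For B) observe that, for fixed $n$, the number $t_n$ depends continuously on $L_n$ and tends to infinity with it. So we can choose $L_n\ge16^n$ with $\Psi(t_n)\le16^{-n}t_n\log t_n$. Then
$$
\int_{\{q>0\}}\Psi(q)\,dx\le C\sum_{n=1}^\infty8^nr_n^2\Psi(t_n)\le C\sum_{n=1}^\infty2^{-n}\frac{\log t_n}{L_n}<\infty .
$$
This completes the proof. $\square$

\vspace{0.3cm}

{\bf Proof of Corollary \ref{cor}.} Suppose that the lower limit is zero, and take $q$ and $D$ from Theorem \ref{sharp} B). The potentials $q$ and $q+1_D$ both belong to the class. They have the same full Cauchy data, and hence the same data on $\widetilde\Gamma$.

If the lower limit is positive, every $q$ in the class satisfies $\int_\Omega|q|\log(1+|q|)\,dx<\infty$. By Theorem \ref{main} it suffices to show that $a(q)=0$. Trudinger's inequality \cite{T} states that $\int_\Omega e^{c|u|^2}dx\le C$ whenever $\|u\|_{H^1(\Omega)}=1$. We use Young's inequality $st\le s\log(1+s)+e^t$ with $s=|q|/\epsilon$ and $t=c|u|^2$. For such $u$ and all $\epsilon,\lambda>0$ it gives
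$$
\int_\Omega|q||u|^2dx\le\lambda\int_\Omega|u|^2dx+\frac1c\int_{\{|q|>\lambda\}}|q|\log\Big(1+\frac{|q|}\epsilon\Big)dx+\frac{C\epsilon}c .
$$
The last two terms are as small as we wish if we first take $\epsilon$ small and then $\lambda$ large. Hence $a(q)=0$. $\square$

\end{document}
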